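\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage{esint}
\usepackage[hidelinks]{hyperref}
\usepackage[capitalise,nameinlink,noabbrev]{cleveref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{d-1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title[Entire solutions asymptotic to unstable cones]{Entire solutions asymptotic to unstable cones in the Alt-Caffarelli problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35R35}
\keywords{Free boundary, Alt-Caffarelli, unstable cones, entire solutions, Cartan polynomials}

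\begin{document}

\begin{abstract}
Minimizing one-phase cones are blow-downs of smooth entire solutions. We prove a desingularization theorem that requires neither minimality nor stability. Consider a symmetry class that contains no linear function and whose least density is smaller than one. We construct entire solutions in this class whose free boundaries avoid the origin and whose blow-downs are cones of least density. In particular, the axially symmetric cone is the blow-down of entire classical solutions in every dimension $d\ge3$. For $d=3$ this answers a question of Jerison and Kamburov. The Cartan cones, including the unstable ones in dimensions $5$, $8$ and $14$, are blow-downs of entire solutions that are classical outside at most finitely many focal submanifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The one-phase problem of Alt and Caffarelli \cite{AC} asks for a function $u\ge0$ such that
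\begin{equation}\label{eq:onephase}
\Delta u=0\quad\text{in }\Omega_u:=\{u>0\},\qquad |\nabla u|=1\quad\text{on }\partial\Omega_u .
\end{equation}
It is the Euler-Lagrange equation of the energy $\int|\nabla u|^2\,dx+|\Omega_u|$. In this paper an \emph{entire solution} is a Lipschitz function $u:\R^d\to[0,\infty)$ that solves \eqref{eq:onephase} in the viscosity sense of \cite{DS} and is stationary, that is,
\begin{equation}\label{eq:stationary}
\int_{\R^d}\Big(\big(|\nabla u|^2+\one_{\Omega_u}\big)\operatorname{div}\xi-2\nabla u\cdot D\xi\,\nabla u\Big)\,dx=0\qquad\text{for all }\xi\in C^1_c(\R^d;\R^d).
\end{equation}
A point of $\partial\Omega_u$ is \emph{regular} if $\Omega_u$ is locally one side of a smooth hypersurface. The solution is \emph{classical} if all these points are regular.

A \emph{cone} is a non-zero $1$-homogeneous entire solution $U$, and its \emph{density} is $\Theta(U):=|\Omega_U\cap B_1|/|B_1|$. It is \emph{flat} if $U=(x\cdot e)_+$ for a unit vector $e$. Cones model both singular points and ends of solutions. A \emph{blow-down} of $u$ is a locally uniform limit of $R_j^{-1}u(R_jx)$, with $R_j\to\infty$.

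Many non-flat cones are now known. The first was the axially symmetric cone $A_d$, see \cite{AC,CJK}. It is unstable for $3\le d\le6$ \cite{CJK} and minimizing for $d=7$ \cite{DJ}. Further examples come from bi-orthogonal symmetry \cite{FTW}, from isoparametric foliations \cite{FTZ}, and from constructions with many boundary components \cite{HKM}. Carducci and Velichkov \cite{CV} showed that the cones associated with Cartan's cubics are unstable for $d=5,8,14$ and minimizing for $d=26$. In dimensions $d\le6$ every non-flat cone with smooth link is unstable \cite{CJK,JS,OAI}.

It is natural to ask which of these cones are limits of solutions without the singularity at the vertex. For minimizing cones there is an answer modeled on the Hardt-Simon theorem \cite{HS}: De Silva, Jerison and Shahgholian \cite{DJS} and Edelen, Spolaor and Velichkov \cite{ESV} constructed smooth entire minimizers on both sides of the cone. Their solutions are found by minimization and controlled by comparison. Neither tool is available for an unstable cone.

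For minimal hypersurfaces, unstable Lawson cones can be smoothed by solving an ODE \cite{Al}. In \eqref{eq:onephase} the same symmetry leaves a free boundary problem in two variables. Jerison and Kamburov \cite[Question 8.9]{JK} asked whether there are entire classical solutions asymptotic to the non-flat cones that exist in $\R^3$. To our knowledge, none was known in any dimension $d\le6$. The catenoid-type solutions of Liu, Wang and Wei \cite{LWW} blow down to $|x_d|$. For $3\le d\le6$, non-flat solutions of finite Morse index are of this type or radial \cite{FFS,LZ}, so the solutions in question must have infinite index.

\subsection{Main results}
Let $d\ge3$. A \emph{symmetry class} is a graded algebra $\A$ of real polynomials on $\R^d$ that contains $1$ and $|x|^2$, is closed under $\Delta$, and contains no non-zero linear function. These are the Laplacian algebras of Mendes and Radeschi \cite{MR} with no linear elements. A function on $\R^d$, on a closed ball centered at $0$, or on $\Sp$ is \emph{invariant} if it is a locally uniform limit of elements of $\A$. The basic example is the algebra of invariants of a compact subgroup of $O(d)$ that fixes no non-zero vector.

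We call $z:\Sp\to[0,\infty)$ \emph{admissible} if it is invariant, belongs to $H^1(\Sp)\setminus\{0\}$, and satisfies
\begin{equation}\label{eq:admissible}
\int_{\Sp}|\nabla z|^2\le(d-1)\int_{\Sp}z^2 .
\end{equation}
We set
$$\Theta_\A:=\inf\Big\{\frac{|\{z>0\}|}{|\Sp|}\ :\ z\text{ admissible}\Big\}.$$
The trace of an invariant cone is admissible, so every such cone has density at least $\Theta_\A$. We assume that $\Theta_\A<1$. This holds, for instance, for every finite group without fixed vectors, since points of $\Sp$ have zero capacity.

We will also use the combustion equation
\begin{equation}\label{eq:comb}
\Delta v=\beta(v),\qquad v\ge0,\qquad\beta(s):=3s(1-s)_+ .
\end{equation}

\begin{theorem}\label{thm:main}
Let $d\ge3$ and let $\A$ be a symmetry class with $\Theta_\A<1$. Then there are invariant entire solutions $u^+$ and $u^-$ of \eqref{eq:onephase} with the following properties.
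\begin{enumerate}[\rm(i)]
\item $u^+(0)=1$, while $u^-\equiv0$ in $B_1$.
\item Every blow-down of $u^\pm$ is a non-flat invariant cone of density $\Theta_\A$.
\item At every free boundary point of $u^\pm$, the density of $\Omega_{u^\pm}$ is strictly less than $\Theta_\A$.
\end{enumerate}
Moreover, for every $a>0$ there is an invariant $C^2$ solution $v$ of \eqref{eq:comb} in $\R^d$ with $v(0)=a$ whose blow-downs satisfy {\rm(ii)}.
\end{theorem}

Thus the singularity at the vertex is removed, and any remaining singularity has lower density. In particular, $u^\pm$ are classical whenever $\Theta_\A$ is the least density of all non-flat cones in $\R^d$.

We apply \cref{thm:main} to the cones considered in \cite{CJK,CV}. Let $P$ be a homogeneous polynomial of degree $g\ge1$ with
\begin{equation}\label{eq:CM}
\Delta P=0\qquad\text{and}\qquad|\nabla P|^2=g^2|x|^{2g-2},
\end{equation}
and write $P(x)=|x|^g\sin(g\theta)$, with $|\theta|\le\frac\pi{2g}$. By M\"unzner's theory \cite{Mu}, $m:=(d-2)/g$ is a positive integer, the focal sets $M_\pm:=\{P=\pm1\}\cap\Sp$ are smooth submanifolds of codimension $m+1$ in $\Sp$, and $\frac\pi{2g}\mp\theta$ is the spherical distance to $M_\pm$. By \eqref{eq:CM}, the function $|x|f(\theta)$ is harmonic where
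\begin{equation}\label{eq:ode}
f''-(d-2)\tan(g\theta)f'+(d-1)f=0 .
\end{equation}
Let $f$ be an even solution with $f(0)>0$. It has a first zero $\theta_P\in(0,\frac\pi{2g})$ by \cref{lem:zero}, and we normalize it by $f'(\theta_P)=-1$. Define the cone
$$U_P(x):=|x|f(\theta)\quad\text{if }|\theta|<\theta_P,\qquad U_P(x):=0\quad\text{otherwise}.$$
For $P=x_d$ this is $A_d$. For $g=3$ we obtain the Cartan cones in dimensions $5,8,14,26$.

\begin{theorem}\label{thm:cartan}
Let $d\ge3$ and let $P$ satisfy \eqref{eq:CM}. There are entire solutions $u^\pm$, depending only on $|x|$ and $|P(x)|$, such that $u^+(0)=1$, $u^-\equiv0$ in $B_1$, and
$$R^{-1}u^\pm(Rx)\to U_P(x)\qquad\text{locally uniformly as }R\to\infty .$$
The rescaled free boundaries converge smoothly away from the origin, and the following holds.
\begin{enumerate}[\rm(i)]
\item If $g=1$, so that $U_P=A_d$ up to a rotation, then $u^\pm$ are classical.
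\item If $g\ge2$, the singular points of $u^\pm$, if any, lie in finitely many dilates of $M_+\cup M_-$. At each of them the blow-up is $A_{m+2}$, extended constantly in the remaining variables.
\item If $U_P$ is unstable, then $u^\pm$ have infinite Morse index.
\end{enumerate}
\end{theorem}

The case $d=3$, $g=1$ answers the question of Jerison and Kamburov. It also shows that the Alt-Caffarelli cone $A_3$ is a limit of classical solutions of a fixed finite topological type. The theorem is new for $A_d$ with $3\le d\le6$, and for the Cartan cones in dimensions $5,8,14$.

The results have two limitations. We cannot exclude the singular submanifolds in \cref{thm:cartan}(ii). They do not arise for \eqref{eq:comb}, so every $U_P$ is the blow-down of $C^2$ solutions of that equation. Also, \cref{thm:main} only concerns cones of least density in a symmetry class. Whether every cone can be desingularized remains open.

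\subsection{Strategy of the proof}
We first solve \eqref{eq:comb} in a large ball with boundary datum $tz$, where $z$ is admissible. The multiplier $t>0$ is left free, and in exchange we prescribe $v(0)=a$. Writing the equation as $\Delta v=c(v)v$ turns this into a fixed point problem, which is solved by Schauder's theorem. No energy is minimized, so the Morse index plays no role.

The main observation is that we never need to estimate $t$. The Weiss energy of $v$ is bounded by a quantity that depends only on the boundary datum. By \eqref{eq:admissible}, the part of this quantity that is quadratic in $t$ is non-positive. Hence the Weiss energy is at most $|\{z>0\}|/|\Sp|$ for every $t$.

Along a minimizing sequence for $\Theta_\A$ we obtain entire solutions of \eqref{eq:comb} with Weiss energy at most $\Theta_\A<1$. This bound replaces stability: it implies non-degeneracy, and it excludes the two-sided limits $|x\cdot e|$. The symmetry excludes flat blow-downs. The solutions $u^+$ and $u^-$ arise by rescaling as $a\to\infty$ and as $a\to0$.

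The monotonicity formula and the passage to the limit from \eqref{eq:comb} to \eqref{eq:onephase} are due to Weiss \cite{We}; see also Kriventsov and Weiss \cite{KW}. The Lipschitz estimate is due to Caffarelli \cite{Ca}. We include proofs of the versions we need.

\subsection{Structure of the paper}
In \cref{sec:comb} we construct the entire solutions of \eqref{eq:comb}. \Cref{sec:limit} studies singular limits under a density bound smaller than one. We prove \cref{thm:main} in \cref{sec:main} and \cref{thm:cartan} in \cref{sec:cartan}. The appendix contains two facts about \eqref{eq:ode}.

\section{Construction of entire solutions of the combustion equation}\label{sec:comb}
Let $\Phi(s):=2\int_0^s\beta$. Then $\Phi(s)=3s^2-2s^3$ on $[0,1]$ and $\Phi=1$ on $[1,\infty)$. We will use that
\begin{equation}\label{eq:Phi}
\Phi(1/2)=1/2\qquad\text{and}\qquad\Phi(1-\Phi)\le\beta .
\end{equation}
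The Weiss energy of a solution $v$ of \eqref{eq:comb} is
$$W(v,x_0,r):=\fint_{B_r(x_0)}\big(|\nabla v|^2+\Phi(v)\big)-\frac d{r^2}\fint_{\partial B_r(x_0)}v^2 .$$
Our goal in this section is the following statement.

\begin{proposition}\label{prop:comb}
There is $L=L(d)$ such that, for every symmetry class $\A$ with $\Theta_\A<1$ and every $a>0$, equation \eqref{eq:comb} has an invariant solution $v_a$ in $\R^d$ with
$$v_a(0)=a,\qquad|\nabla v_a|\le L,\qquad W(v_a,x_0,r)\le\Theta_\A\quad\text{for all }x_0\in\R^d,\ r>0 .$$
\end{proposition}

\subsection{Invariant functions}
Let $X_R$ be the Banach algebra of invariant functions on $\overline B_R$, with the supremum norm. By Weierstrass' theorem, it is closed under composition with continuous functions. Since $\A$ is graded, dilations preserve invariance. Let $G_R$ be the inverse of $-\Delta$ in $B_R$ with zero boundary values.

\begin{lemma}\label{lem:inv}
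The operator $G_R$ maps $X_R$ into itself. If $z$ is invariant on $\Sp$, the harmonic extension of $z(\cdot/R)$ to $B_R$ belongs to $X_R$. Invariant functions are orthogonal to linear functions on every sphere centered at the origin.
\end{lemma}
\begin{proof}
Let $\A_k$ be the finite dimensional space of elements of $\A$ of degree at most $k$. The map $q\mapsto\Delta\big((R^2-|x|^2)q\big)$ sends $\A_k$ into itself. It is injective by the maximum principle, and hence onto. So $G_R$ maps $\A$ into $\A$. The harmonic extension of the boundary values of $q\in\A$ is $q+G_R(\Delta q)$, which belongs to $\A$. The first two claims follow by uniform approximation.

Let $q\in\A$ be homogeneous of degree $k$, and let $\ell$ be linear. Integration by parts on the sphere gives
$$\big(k(k+d-2)-(d-1)\big)\int_{\Sp}q\ell=\int_{\Sp}(\Delta q)\,\ell .$$
The coefficient on the left vanishes only for $k=1$, and then $q=0$ by assumption. Induction on $k$ gives $\int_{\Sp}q\ell=0$.
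\end{proof}

\subsection{The Weiss energy}
We denote by $\partial_\nu$ and $\nabla_\tau$ the normal and tangential derivatives on spheres.

\begin{lemma}\label{lem:weiss}
Let $v$ solve \eqref{eq:comb} in $B_R(x_0)$. For $0<r<R$, we have
\begin{align}
\frac{d}{dr}W(v,x_0,r)&\ge\frac{2d}r\fint_{\partial B_r(x_0)}\Big(\partial_\nu v-\frac vr\Big)^2,\label{eq:mono}\\
W(v,x_0,r)&\le\fint_{\partial B_r(x_0)}\Big(|\nabla_\tau v|^2-(d-1)\frac{v^2}{r^2}+\Phi(v)\Big).\label{eq:upper}
\end{align}
\end{lemma}
\begin{proof}
Let $x_0=0$ and $e:=|\nabla v|^2+\Phi(v)$. The tensor $eI-2\nabla v\otimes\nabla v$ is divergence free. Testing it with $x$, and the equation with $v$, we get
$$d\int_{B_r}e=r\int_{\partial B_r}\big(e-2(\partial_\nu v)^2\big)+2\int_{B_r}|\nabla v|^2,\qquad
\int_{B_r}|\nabla v|^2=\int_{\partial B_r}v\,\partial_\nu v-\int_{B_r}v\beta(v).$$
Let $E$ be the right-hand side of \eqref{eq:upper}, and set
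$$D:=\fint_{\partial B_r}\Big(\partial_\nu v-\frac vr\Big)^2\ge0,\qquad N:=\frac2d\fint_{B_r}v\beta(v)\ge0 .$$
The two identities give $W=E-D-N$, which proves \eqref{eq:upper}. Differentiating the definition of $W$, we find
$$\frac rd\,W'=\fint_{\partial B_r}\Big(e-\frac{2v\,\partial_\nu v}{r}+\frac{2v^2}{r^2}\Big)-\fint_{B_r}e=E+D-W=2D+N .$$
This proves \eqref{eq:mono}.
\end{proof}

\subsection{Solutions in a ball}
\begin{lemma}\label{lem:ball}
Let $z$ be admissible and let $a,R>0$. There are $t>0$ and a solution $v\in X_R$ of \eqref{eq:comb} in $B_R$ with $v(0)=a$ and $v=tz(\cdot/R)$ on $\partial B_R$. It satisfies
\begin{equation}\label{eq:bound}
W(v,0,r)\le\frac{|\{z>0\}|}{|\Sp|}\qquad\text{for all }r<R .
\end{equation}
\end{lemma}
\begin{proof}
Set $c(s):=3(1-s)_+$, so that $\beta(s)=c(s)s$. Let $h_0\in X_R$ be the harmonic extension of $z(\cdot/R)$. For $w\in X_R$ with $w\ge0$, consider the linear problem
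\begin{equation}\label{eq:linear}
\Delta h=c(w)h\quad\text{in }B_R,\qquad h=h_0\quad\text{on }\partial B_R .
\end{equation}
It is equivalent to $h+G_R(c(w)h)=h_0$. By \cref{lem:inv}, the operator $h\mapsto h+G_R(c(w)h)$ is a compact perturbation of the identity of $X_R$. It is injective because $c(w)\ge0$. So \eqref{eq:linear} has a unique solution $h_w$, which belongs to $X_R$ and depends continuously on $w$.

Let $h_*$ solve \eqref{eq:linear} with $c(w)$ replaced by $3$. By the maximum principle, $h_*\le h_w\le\max z$ and $h_*(0)>0$. Hence
$$T(w):=\frac{a}{h_w(0)}\,h_w$$
maps the closed convex set $\{w\in X_R:0\le w\le a\max z/h_*(0)\}$ continuously into itself. Its image is relatively compact, since $G_R$ is compact. Schauder's theorem gives a fixed point $v$. It solves \eqref{eq:comb}, with $v(0)=a$ and $t=a/h_v(0)$.

We have $v=th_0-G_R(\beta(v))$. The last term is $C^1$ in $\overline B_R$ and vanishes on $\partial B_R$. Expanding in spherical harmonics, we see that $h_0(r\,\cdot)\to z$ in $H^1(\Sp)$ as $r\uparrow R$. So $v(r\,\cdot)\to tz$ in $H^1(\Sp)$ and uniformly. By \cref{lem:weiss}, for every $r<R$,
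$$W(v,0,r)\le\frac{t^2}{R^2}\fint_{\Sp}\big(|\nabla z|^2-(d-1)z^2\big)+\fint_{\Sp}\Phi(tz).$$
The first term is non-positive by \eqref{eq:admissible}, and $\Phi(tz)\le\one_{\{z>0\}}$. This proves \eqref{eq:bound}.
\end{proof}

\subsection{Passage to the whole space}
The next estimate does not depend on the boundary datum.

\begin{lemma}\label{lem:lip}
If $v$ solves \eqref{eq:comb} in $B_R$, with $R\ge8$, then $|\nabla v|\le C(d)\big(1+v(0)/R\big)$ in $B_{R/4}$.
\end{lemma}
\begin{proof}
Suppose that $v(y)\le1$ and $|y|\le 3R/4$. The Harnack inequality for $\Delta v=c(v)v$ gives $v\le C$ in $B_{1/2}(y)$. Hence $|\nabla v(y)|\le C$.

Now let $x\in B_{R/4}$ with $v(x)>1$, and let $\rho$ be the distance from $x$ to $\{v\le1\}$. If $\rho\le R/2$, then $v-1$ is positive and harmonic in $B_\rho(x)$ and vanishes at some $y\in\partial B_\rho(x)$. The gradient estimate for positive harmonic functions and Hopf's lemma give
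$$|\nabla v(x)|\le C\,\frac{v(x)-1}\rho\le C|\nabla v(y)|\le C .$$
If $\rho>R/2$, then $v$ is positive and harmonic in $B_{R/2}(x)$. By the Harnack inequality, $|\nabla v(x)|\le Cv(0)/R$.
\end{proof}

\begin{proof}[Proof of \cref{prop:comb}]
Take admissible functions $z_j$ with $|\{z_j>0\}|/|\Sp|\to\Theta_\A$, and apply \cref{lem:ball} with $z=z_j$ and $R=j$. By \cref{lem:lip} and Schauder estimates, a subsequence of the solutions converges in $C^2_{\rm loc}(\R^d)$. The limit $v_a$ is invariant, solves \eqref{eq:comb}, and satisfies $v_a(0)=a$, $|\nabla v_a|\le L(d)$ and $W(v_a,0,r)\le\Theta_\A$ for all $r$.

Since $v_a$ is Lipschitz, $W(v_a,x_0,r)-W(v_a,0,r)\to0$ as $r\to\infty$, for each fixed $x_0$. The bound at $x_0$ then follows from \eqref{eq:mono}.
\end{proof}

\section{Singular limits with density less than one}\label{sec:limit}
No symmetry is used in this section. Fix $L>0$ and $\kappa<1$. Let $\V$ be the set of solutions $v$ of \eqref{eq:comb} in $\R^d$ with
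$$|\nabla v|\le L\qquad\text{and}\qquad W(v,x_0,r)\le\kappa\quad\text{for all }x_0,r .$$
Let $\C$ be the set of locally uniform limits of sequences $\eps_jv_j(\cdot/\eps_j)$, where $v_j\in\V$ and $\eps_j\to0$. It is closed under translations, under the rescalings $u\mapsto r^{-1}u(r\,\cdot)$, and under locally uniform limits. For $u\in\C$ we define $W(u,x_0,r)$ with $\one_{\Omega_u}$ in place of $\Phi(v)$. The following proposition collects the properties of $\C$.

\begin{proposition}\label{prop:limit}
Every $u\in\C$ is an entire solution of \eqref{eq:onephase}. Moreover:
\begin{enumerate}[\rm(i)]
\item There is $c=c(d,L,\kappa)>0$ such that $\sup_{B_r(x)}u\ge cr$ for all $x\in\overline\Omega_u$ and $r>0$.
\item $W(u,x_0,r)$ is non-decreasing in $r$ and at most $\kappa$. If it is constant, then $u$ is $1$-homogeneous about $x_0$.
\item Every blow-up of $u$ at $x_0\in\partial\Omega_u$ is a cone in $\C$ of density $W(u,x_0,0^+)$. If $u\not\equiv0$, every blow-down is a cone in $\C$ of density $W(u,x_0,\infty)$, for any $x_0$. The blow-downs of any $v\in\V\setminus\{0\}$ are also cones in $\C$.
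\item Every cone $U\in\C$ has connected positivity set and $\Theta(U)\le\kappa$. Its trace satisfies \eqref{eq:admissible} with equality.
\item If a blow-up of $u$ at $x_0\in\partial\Omega_u$ is flat, then $x_0$ is regular.
\end{enumerate}
\end{proposition}

\subsection{Non-degeneracy}
\begin{lemma}\label{lem:nondeg}
Every $v\in\V\setminus\{0\}$ satisfies $\sup v>1$. There is $c=c(d,L,\kappa)>0$ such that, if $v\in\V$ and $v(x)\ge1$, then $\sup_{B_r(x)}v\ge cr$ for all $r>0$.
\end{lemma}
\begin{proof}
Suppose that $s:=\sup v\in(0,1]$. A sequence of translates of $v$ converges to an element of $\V$ that attains the maximum $s$. Being subharmonic, it is constant. Then $\beta(s)=0$, so $s=1$. But the Weiss energy of the constant $1$ is $1-d/r^2$, which exceeds $\kappa$ for large $r$. This proves the first claim.

For the second, set $M(r):=\sup_{B_r(x)}v\ge1$. We claim that, for $\delta=\delta(d,L,\kappa)\in(0,1)$ small,
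\begin{equation}\label{eq:iterate}
M(4r)\le\delta r\qquad\Longrightarrow\qquad M(r)\le\delta r/4 .
\end{equation}
Assume that $M(4r)\le\delta r$, so that $r\ge1$. Testing the equation with a cut-off function gives
$$\fint_{B_{2r}(x)}\beta(v)\le\frac{CM(4r)}{r^2}\le\frac{C\delta}r .$$
Let $b$ be the average of $\Phi(v)$ on $B_{2r}(x)$. Since $|\nabla\Phi(v)|\le2L\beta(v)$, the Poincar\'e inequality gives $\fint_{B_{2r}(x)}|\Phi(v)-b|\le C\delta$. Therefore, by \eqref{eq:Phi},
$$b(1-b)\le\fint_{B_{2r}(x)}\Big(\Phi(v)\big(1-\Phi(v)\big)+|\Phi(v)-b|\Big)\le C\delta .$$
On the other hand, $W(v,x,2r)\le\kappa$ implies $b\le\kappa+d\delta^2$. For small $\delta$ we thus have $1-b\ge(1-\kappa)/2$, and so $b\le C\delta$.

By \eqref{eq:Phi}, the set $\{v\ge1/2\}$ fills at most a fraction $2b$ of $B_{2r}(x)$. We apply the mean value inequality to the subharmonic function $(v-1/2)_+$, on balls of radius $r$ centered in $B_r(x)$. Since $M(r)\ge1$, we obtain
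$$M(r)\le2\big(M(r)-\tfrac12\big)\le2^{d+2}\,b\,M(2r)\le C\delta\,M(4r).$$
This proves \eqref{eq:iterate} for small $\delta$.

If $M(4r)\le\delta r$ for some $r$, iteration of \eqref{eq:iterate} gives $M(4^{-k}r)\to0$, contradicting $M\ge1$. So we may take $c=\delta/4$.
\end{proof}

\subsection{Compactness}
\begin{lemma}\label{lem:compact}
Let $v_j\in\V$ and $\eps_j\to0$, and suppose that $u_j:=\eps_jv_j(\cdot/\eps_j)\to u$ locally uniformly. Then $u$ is harmonic in $\Omega_u$, $\nabla u_j\to\nabla u$ in $L^2_{\rm loc}$, and $\Phi(u_j/\eps_j)\to\one_{\Omega_u}$ in $L^1_{\rm loc}$.
\end{lemma}
\begin{proof}
On compact subsets of $\Omega_u$ we eventually have $u_j>\eps_j$, so $u$ is harmonic in $\Omega_u$. The functions $\mu_j:=\Delta u_j\ge0$ are bounded in $L^1_{\rm loc}$, because $|\nabla u_j|\le L$. They are supported in $\{u_j\le\eps_j\}$. Hence, for $\eta\in C^1_c(\R^d)$,
$$\int\eta|\nabla u_j|^2=-\int u_j\nabla\eta\cdot\nabla u_j-\int\eta u_j\mu_j\ \longrightarrow\ -\int u\nabla\eta\cdot\nabla u=\int\eta|\nabla u|^2 .$$
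The last equality follows by testing $\Delta u=0$ with $\eta(u-\delta)_+$ and letting $\delta\to0$. This gives the strong convergence of the gradients.

The functions $\chi_j:=\Phi(u_j/\eps_j)$ satisfy $|\nabla\chi_j|\le2L\mu_j$ and, by \eqref{eq:Phi}, $\chi_j(1-\chi_j)\le\eps_j\mu_j$. So every subsequence has a further subsequence that converges in $L^1_{\rm loc}$ to a function $\chi$ with values in $\{0,1\}$. Clearly $\chi=1$ in $\Omega_u$. The bound on the Weiss energy passes to the limit:
$$\fint_{B_r(x)}\big(|\nabla u|^2+\chi\big)-\frac d{r^2}\fint_{\partial B_r(x)}u^2\le\kappa .$$
Almost every $x\in\{u=0\}$ is a Lebesgue point of $\chi$ at which $u$ is differentiable, with $\nabla u(x)=0$. Letting $r\to0$ at such a point gives $\chi(x)\le\kappa<1$. Hence $\chi=\one_{\Omega_u}$ almost everywhere.
\end{proof}

By a diagonal argument, locally uniform convergence $u_j\to u$ within $\C$ also implies that $\nabla u_j\to\nabla u$ in $L^2_{\rm loc}$ and $\one_{\Omega_{u_j}}\to\one_{\Omega_u}$ in $L^1_{\rm loc}$. In both situations the Weiss energies converge.

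\subsection{Cones and the free boundary condition}
We recall the spherical Faber-Krahn inequality \cite{Sp}: a non-zero function $z\ge0$ in $H^1(\Sp)$ that satisfies \eqref{eq:admissible} is positive on a set of measure at least $|\Sp|/2$.

\begin{proof}[Proof of \cref{prop:limit}]
Let $u\in\C$. It is Lipschitz, subharmonic, and harmonic in $\Omega_u$. The identity \eqref{eq:stationary} follows from \cref{lem:compact} and the divergence free tensor in the proof of \cref{lem:weiss}. Claim (i) follows from \cref{lem:nondeg}. Passing to the limit in \eqref{eq:mono}, we get, for $0<r<R$,
$$W(u,x_0,R)-W(u,x_0,r)\ge\frac2{|B_1|}\int_{B_R(x_0)\setminus B_r(x_0)}\frac{\big((x-x_0)\cdot\nabla u-u\big)^2}{|x-x_0|^{d+2}}\,dx ,$$
which proves (ii).

The blow-ups and blow-downs in (iii) belong to $\C$. They have constant Weiss energy, equal to the corresponding limit of $W$, and so they are $1$-homogeneous. They are non-zero by (i) or by \cref{lem:nondeg}.

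Let $U\in\C\setminus\{0\}$ be $1$-homogeneous, with trace $z$. Integration by parts gives $\int_{B_1}|\nabla U|^2=\int_{\Sp}z^2$. This is equivalent to equality in \eqref{eq:admissible}, and it shows that $W(U,0,r)=\Theta(U)$. The same equality holds for the restriction of $U$ to each component of $\Omega_U$. By the Faber-Krahn inequality, each component has density at least $1/2$. Since $\Theta(U)\le\kappa<1$, there is only one component. Thus (iii) and (iv) follow once the viscosity condition is verified.

For this we show that
\begin{equation}\label{eq:half}
\text{if $\Omega_U$ contains or is contained in $\{x\cdot e>0\}$, with $|e|=1$, then $U=(x\cdot e)_+$.}
\end{equation}
If $\Omega_U\subset\{x\cdot e>0\}$, then $z$ is a first Dirichlet eigenfunction of the hemisphere. So $U=\alpha(x\cdot e)_+$ with $\alpha>0$. Taking $\xi=\eta e$ in \eqref{eq:stationary} gives $\alpha=1$.

If $\Omega_U\supset\{x\cdot e>0\}$, the non-negative measure $\mu:=\Delta_{\Sp}z+(d-1)z$ is supported in $\{x\cdot e\le0\}$, and $\int x\cdot e\,d\mu=0$. Hence $U$ is harmonic in $\{x\cdot e<0\}$. It cannot be positive there, because $\Theta(U)<1$. So it vanishes there, and we are in the first case. This proves \eqref{eq:half}.

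Now let $\varphi\in C^2$, and suppose that $\varphi_+$ touches $u$ from below at $x_0\in\partial\Omega_u$, with $\nabla\varphi(x_0)\ne0$. Every blow-up $U$ at $x_0$ satisfies $U\ge(\nabla\varphi(x_0)\cdot x)_+$. By \eqref{eq:half}, $|\nabla\varphi(x_0)|\le1$. Touching from above gives $|\nabla\varphi(x_0)|\ge1$ in the same way. So $u$ is a viscosity solution.

Finally, suppose that a blow-up at $x_0$ is $(x\cdot e)_+$. By (i), for every $\delta>0$ some rescaling of $u$ about $x_0$ lies between $(x\cdot e-\delta)_+$ and $(x\cdot e+\delta)_+$ in $B_1$. For $\delta$ smaller than a dimensional constant, De Silva's theorem \cite{DS} states that the free boundary of such a viscosity solution is a $C^{1,\alpha}$ graph in $B_{1/2}$. It is then smooth, with uniform estimates, by \cite{KN}. This proves (v).
\end{proof}

\section{Desingularization of the cones of least density}\label{sec:main}
We now combine the two previous sections, taking $\kappa=\Theta_\A$ and $L$ as in \cref{prop:comb}. Thus $v_a\in\V$ for every $a>0$.

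\begin{proof}[Proof of \cref{thm:main}]
\emph{Construction of $u^\pm$.} The functions $a^{-1}v_a(a\,\cdot)$ are $L$-Lipschitz and equal to $1$ at the origin. Along a sequence $a\to\infty$ they converge to an invariant function $u^+\in\C$ with $u^+(0)=1$.

For $a<1$, let $r_a$ be the distance from the origin to $\{v_a\ge1\}$. It is finite by \cref{lem:nondeg}. The Harnack inequality gives $\sup_{B_r}v_a\le C(d,r)\,a$ for every $r$, so $r_a\to\infty$ as $a\to0$. Along a sequence $a\to0$, the functions $r_a^{-1}v_a(r_a\,\cdot)$ converge to an invariant function $u^-\in\C$ that vanishes in $B_1$. We apply \cref{lem:nondeg} at a point of $\partial B_{r_a}$ where $v_a=1$, and obtain $\sup_{B_2}u^-\ge c$. So $u^-\not\equiv0$. By \cref{prop:limit}, $u^\pm$ are entire solutions, and (i) holds.

\smallskip
\emph{The blow-downs.} Let $U$ be a blow-down of $u^+$, $u^-$ or $v_a$. By \cref{prop:limit}, it is an invariant cone with $\Theta(U)\le\Theta_\A$, and its trace is admissible. Hence $\Theta(U)=\Theta_\A$. It is not flat, since $(x\cdot e)_+$ is not orthogonal to $x\cdot e$ on the sphere, while invariant functions are, by \cref{lem:inv}. This proves (ii) and the last assertion of the theorem.

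\smallskip
\emph{The density drop.} Let $u=u^\pm$ and $x_0\in\partial\Omega_u$. By \cref{prop:limit}, the density of $\Omega_u$ at $x_0$ exists and equals
$$W(u,x_0,0^+)\le W(u,x_0,\infty)=\Theta_\A .$$
Suppose that equality holds. Then $u$ is homogeneous about $x_0$, so $K:=\Omega_u-x_0$ is invariant under dilations and has density $\Theta_\A$. Let $\gamma$ be the standard Gaussian measure, and set
$$F(t):=\int\one_K(y-tx_0)\,d\gamma(y).$$
This function is smooth, and
$$F(0)=\Theta_\A\in(0,1),\qquad F'(t)=-\int(y\cdot x_0)\,\one_K(y-tx_0)\,d\gamma(y).$$
For $t>0$ we have $\one_K(y-tx_0)=\one_{\Omega_u}(y/t)$. This is the pointwise limit of the invariant functions $\min\{ku(y/t),1\}$ as $k\to\infty$. Hence $F'(t)=0$ by \cref{lem:inv}, and $F\equiv\Theta_\A$ on $[0,\infty)$. But by (i), as $t\to\infty$, we have $F(t)\to1$ for $u^+$ and $F(t)\to0$ for $u^-$. This contradiction proves (iii).
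\end{proof}

\section{The axially symmetric and Cartan cones}\label{sec:cartan}
Let $P$ satisfy \eqref{eq:CM}, and let $\A:=\R[|x|^2,P^2]$. For integers $i,k\ge0$,
$$\Delta\big(|x|^{2i}P^{2k}\big)=2i(2i+d-2+4gk)\,|x|^{2i-2}P^{2k}+2k(2k-1)g^2\,|x|^{2i+2g-2}P^{2k-2}.$$
So $\A$ is a symmetry class. By the Stone-Weierstrass theorem, the invariant functions are the continuous functions of $|x|$ and $|\theta|$. The trace of $U_P$ is admissible, and hence $\Theta_\A\le\Theta(U_P)<1$. Let $\C$ and $u^\pm$ be as in \cref{sec:main}. It remains to identify the blow-downs and the blow-ups.

\subsection{The blow-downs}
\begin{lemma}\label{lem:down}
The only invariant cone in $\C$ is $U_P$. In particular, $\Theta_\A=\Theta(U_P)$.
\end{lemma}
\begin{proof}
Let $U\in\C$ be an invariant cone. By \cref{prop:limit}(iv), $\Omega_U$ is connected. So $\Omega_U=\{\theta\in I\}$ for an interval $I$ that is symmetric about $0$. In this set $U/|x|$ is a positive even solution of \eqref{eq:ode}, and hence a multiple of $f$. Since $U$ is continuous, $I=(-\theta_P,\theta_P)$. The free boundary condition fixes the multiple, so $U=U_P$. The last claim follows from \cref{thm:main}(ii).
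\end{proof}

\subsection{The blow-ups}
Let $Z$ be the cone over $M_+\cup M_-$.

\begin{lemma}\label{lem:up}
Let $u=u^\pm$, let $x_0\in\partial\Omega_u$, and let $V$ be a blow-up of $u$ at $x_0$. If $x_0\notin Z$, then $V$ is flat. If $x_0\in Z$, then $V$ depends only on $s:=y\cdot x_0/|x_0|$ and on the component $y''\in\R^{m+1}$ of $y$ normal to $Z$ at $x_0$. In this case $V$ is $s_+$, $(-s)_+$, or $A_{m+2}(y'',s)$.
\end{lemma}
\begin{proof}
We have $x_0\ne0$ by \cref{thm:main}(i). If $x_0\notin Z$, the functions $|x|$ and $\theta$ are smooth near $x_0$ and have independent gradients. So $V$ depends on two variables. It is then harmonic and $1$-homogeneous in a single planar sector, which must be a half-plane. By \eqref{eq:half}, $V$ is flat.

Let $x_0\in Z$. Near $x_0$, the function $u$ depends only on $|x|$ and on the spherical distance from $x/|x|$ to the focal submanifold. We use the radial variable together with tubular coordinates around this submanifold. After a linear normalization, these coordinates have isometric differential at $x_0$, and they show that $V$ depends only on $s$ and $|y''|$.

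Set $k:=m+2\ge3$, and write $s=\rho\sin\vartheta$, $|y''|=\rho\cos\vartheta$ and $V=\rho\,\zeta(\vartheta)$. Since $\Omega_V$ is connected, $\zeta$ is positive exactly on an interval, with endpoints $\vartheta_1<\vartheta_2$ in $[-\frac\pi2,\frac\pi2]$. There it solves
\begin{equation}\label{eq:axial}
\zeta''-(k-2)\tan\vartheta\,\zeta'+(k-1)\zeta=0 .
\end{equation}
One solution is $\sin\vartheta$. By reduction of order, every solution that is not a multiple of it is unbounded at $\pm\frac\pi2$. So if an endpoint is $\pm\frac\pi2$, then $V=(\pm s)_+$.

Otherwise $\zeta(\vartheta_1)=\zeta(\vartheta_2)=0$, and the free boundary condition gives $\zeta'(\vartheta_1)=1=-\zeta'(\vartheta_2)$. By \cref{lem:band}, $\zeta$ is even. Hence $V=A_k$.
\end{proof}

\subsection{Conclusion of the proofs}
\begin{proof}[Proof of \cref{thm:cartan}]
Let $u=u^\pm$ and $u_R:=R^{-1}u(R\,\cdot)$. By \cref{lem:down}, $u_R\to U_P$ locally uniformly. By \cref{prop:limit}(i), $u_R$ eventually vanishes on every compact subset of the interior of $\{U_P=0\}$. The free boundary of $U_P$ is smooth away from the origin. So the flatness estimates recalled in the proof of \cref{prop:limit}(v) give smooth convergence of the free boundaries there.

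If $g=1$, then $m+2=d$. By \cref{lem:up} and \cref{prop:limit}(v), at a singular point the blow-up would be $A_d$. Its density is $\Theta_\A$ by \cref{lem:down}. This contradicts \cref{thm:main}(iii), and proves (i).

For (ii), \cref{lem:up} shows that all singular points lie in $Z$ and have the stated blow-up. Fix $\xi\in M_+$. By invariance, it is enough to show that the closed set
$$S:=\{r>0:\ r\xi\in\partial\Omega_u\}$$
is finite. It is bounded away from $0$ by \cref{thm:main}(i). It is bounded, because $u_R$ vanishes near $\xi$ for large $R$.

Suppose that $r_j\to r_0$ in $S$, with $r_j\ne r_0$. We blow up $u$ at $r_0\xi$ along the scales $|r_j-r_0|$. By \cref{prop:limit}(i), the limit has a free boundary point with $s=\pm1$ and $y''=0$. None of the three cones in \cref{lem:up} has such a point. So $S$ is finite.

For (iii), recall from \cite{CJK} the second variation
$$Q_u(\varphi)=\int_{\Omega_u}|\nabla\varphi|^2\,dx-\int_{\partial\Omega_u}H\varphi^2\,d\mathcal H^{d-1},$$
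where $H$ is the mean curvature of the free boundary and $\varphi$ is supported away from the singular points. If $U_P$ is unstable, then $Q_{U_P}(\varphi)<0$ for some $\varphi\in C^1_c(\R^d\setminus\{0\})$. By smooth convergence, $Q_{u_R}(\varphi)<0$ for all large $R$. For a rapidly increasing sequence $R_j$, the functions $\varphi(\cdot/R_j)$ have disjoint supports. They span an infinite dimensional space on which $Q_u$ is negative definite.
\end{proof}

\appendix
\section{Two facts about the angular equation}
\begin{lemma}\label{lem:zero}
An even solution $f$ of \eqref{eq:ode} with $f(0)>0$ has a zero in $(0,\frac\pi{2g})$.
\end{lemma}
\begin{proof}
With $w:=\cos^m(g\theta)$, the equation reads $(wf')'=-(d-1)wf$. If $f>0$ on $[0,\frac\pi{2g})$, then $f'\le-c/w$ on $[\frac\pi{4g},\frac\pi{2g})$ for some $c>0$. Since $m\ge1$, the function $1/w$ is not integrable there. So $f\to-\infty$, a contradiction.
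\end{proof}

The next lemma is the uniqueness of the axially symmetric cone, which is also contained in \cite{FTZ}.

\begin{lemma}\label{lem:band}
Let $k\ge3$, and let $\zeta$ solve \eqref{eq:axial} in $(-\frac\pi2,\frac\pi2)$. Suppose that $\zeta>0$ between two zeros $\vartheta_1<\vartheta_2$, and that $|\zeta'(\vartheta_1)|=|\zeta'(\vartheta_2)|$. Then $\zeta$ is even.
\end{lemma}
\begin{proof}
The function $\zeta$ is not a multiple of $\sin\vartheta$. By Sturm's separation theorem, $\vartheta_1<0<\vartheta_2$. The Wronskian
$$C:=\cos^{k-2}\vartheta\,\big(\zeta\cos\vartheta-\zeta'\sin\vartheta\big)$$
is constant and equals $\zeta(0)>0$. By \eqref{eq:axial},
$$\big(\zeta^2+(\zeta')^2\big)'=-2(k-2)\,C\,\zeta'\cos^{1-k}\vartheta .$$
We integrate over $(\vartheta_1,\vartheta_2)$. The left-hand side gives zero, and an integration by parts yields
\begin{equation}\label{eq:balance}
\int_{\vartheta_1}^{\vartheta_2}\zeta(\vartheta)\,\frac{\sin\vartheta}{\cos^k\vartheta}\,d\vartheta=0 .
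\end{equation}
The odd part of $\zeta$ is $\alpha\sin\vartheta$, for some $\alpha\in\R$. If $\alpha>0$, then $\zeta(\vartheta)>\zeta(-\vartheta)>0$ for $0<\vartheta<-\vartheta_1$. Hence $\vartheta_2\ge-\vartheta_1$, and the integral in \eqref{eq:balance} is positive. The case $\alpha<0$ is symmetric. So $\alpha=0$.
\end{proof}

\end{document}
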